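\documentclass{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\ep}{\epsilon}
\newcommand{\thalf}{\tfrac12}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathsf T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\begin{document}

\title{The fourth moment of Eisenstein series on small balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We evaluate, with a power saving, the fourth moment of the Eisenstein series $E(z,\frac12+iT)$ over every ball of radius at least $T^{-2/7+\ep}$ in a fixed compact set. The answer is the one predicted by the Random Wave Conjecture.
\end{abstract}

\maketitle

\section{Introduction}

The Random Wave Conjecture (RWC), which goes back to Berry \cite{ber} and was formulated for the modular surface by Hejhal and Rackner \cite{hejrac}, predicts that automorphic forms of large eigenvalue have Gaussian moments. Let $E(z,s)$ be the Eisenstein series for $\Gamma={\rm SL}(2,\Z)$, and write $E_T(z)=E(z,\frac12+iT)$ and $d\mu=y^{-2}dxdy$. For the fourth moment the conjecture says that, on a compact regular set $\Omega$,
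\begin{equation}\label{rwc}
\frac1{\vol(\Omega)}\int_\Omega|E_T|^4\,d\mu\sim3\Big(\frac1{\vol(\Omega)}\int_\Omega|E_T|^2\,d\mu\Big)^2
\end{equation}
as $T\to\infty$. Luo and Sarnak \cite{luosar} evaluated the right hand side, and work of Spinu \cite{spi} and Humphries \cite{hum} gives an upper bound of the correct order for the left. Djankovi\'c and Khan \cite{dk1,dk2} proposed a regularized integral over the whole surface as a substitute for \eqref{rwc}, and showed that it equals $\frac{72}{\pi}\log^2T+O(\log^{5/3+\ep}T)$. They later treated the truncated Eisenstein series \cite{dk3}. For Hecke Maass cusp forms, Ki \cite{ki} bounded the fourth moment by $T^\ep$, and Zhu \cite{zhu} has recently obtained the asymptotic against any fixed bounded continuous weight.

Since $E_T$ has wavelength about $1/T$, one expects \eqref{rwc} to persist when $\Omega$ shrinks with $T$. This is difficult already for the second moment. Young \cite{you} evaluated it on balls of radius $T^{-\vartheta}$ for $\vartheta<\frac19$, and Humphries \cite{hum} extended the range to $\vartheta<\frac16$. We prove \eqref{rwc} on all such balls for $\vartheta<\frac27$, with lower order terms and a power saving.

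Let $\xi(s)=\pi^{-s/2}\Gamma(s/2)\zeta(s)$, let $E^{(0)}(z)$ be the constant term in the Laurent expansion of $E(z,s)$ at $s=1$, and put
\[
\sigma_T(z)=\frac{12}\pi\Re\frac{\xi'}{\xi}(1+2iT)+2E^{(0)}(z).
\]
On compact sets we have $\sigma_T(z)=\frac6\pi\log T+O(\log^{2/3+\ep}T)$, by \cite[Theorem 8.29]{iwakow}.

\begin{theorem}\label{main}
Fix $\vartheta<\frac27$ and a compact subset of $\mathbb H$. There is a $\delta>0$ such that, uniformly for all balls $B$ of radius at least $T^{-\vartheta}$ in this set,
\[
\frac1{\vol(B)}\int_B|E_T(z)|^4\,d\mu=\frac1{\vol(B)}\int_B\big(3\sigma_T(z)^2-6E(z,2)\big)\,d\mu+O(T^{-\delta}).
\]
Moreover \eqref{rwc} holds uniformly for $\Omega=B$, and it holds for every fixed compact $\Omega$ of positive area whose boundary has measure zero.
\end{theorem}

To put the exponent in context, note that a sharp bound for the fourth moment on all balls of radius $r$ implies $E_T(z)\ll(Tr)^{1/2+\ep}$. The radius $T^{-1/4}$ therefore corresponds to the bound $T^{3/8+\ep}$ given by the amplified pre-trace formula \cite{huaxu}, and the radius $T^{-1/3}$ to Blomer's Weyl-type bound $T^{1/3+\ep}$ \cite{blo}. Theorem \ref{main} passes the first threshold. It does not reach the second, which would be the natural next goal.

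We will work with a smooth average. Fix $0<\kappa\le\frac1{100}$ and put
\[
r=T^{-2/7+\kappa}.
\]
Given $z_0\in\mathbb H$, use the Poincar\'e disc centered at $z_0$, with Lebesgue measure $dz$. Let $\psi(z)=r^{-1}\psi_0(z/r)$, where $\psi_0\ge0$ is a fixed smooth radial function supported in the unit disc with $\int\psi_0^2=1$, and write $\langle f\rangle=\int\psi^2f\,dz$.

\begin{theorem}\label{smooth}
Uniformly for $z_0$ in a compact set, we have
\[
\big\langle|E_T|^4\big\rangle=\big\langle3\sigma_T^2-6E(\cdot,2)\big\rangle+O(T^{-\kappa/16+\ep}).
\]
\end{theorem}

Theorem \ref{main} follows on taking $\kappa<\frac27-\vartheta$. Indeed $\langle\cdot\rangle$ is given by a nonnegative point-pair invariant of mass one and radius $O(r)$. Integrating over $z_0$ in $B$ or $\Omega$, enlarged or shrunk by $O(r)$, gives upper and lower bounds that match. The right hand side of \eqref{rwc} is handled in the same way using Lemma \ref{que} below.

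Our proof does not expand the fourth moment spectrally. We write $E_T$ as a sum of about $T$ waves indexed by lattice vectors, as in \cite{blo}. Four waves can interact only if their directions form two opposite pairs, and the three pairings give the factor 3. This is the geometry behind the $L^4$ estimates of Fefferman \cite{fef} and C\'ordoba \cite{cor}, and it is also how the constant arises in \cite{zhu}. The difficulty lies in four nearly parallel waves, at angles of size $1/n$ say. To control them we must show that $E_T$ does not concentrate on about $n$ thin tubes through the ball. For the relation between tubes, $L^p$ norms and amplification in other settings, see \cite{blasog,mar,houhua}.

For $n$ larger than about $T^{2/7}$ we treat each tube by van der Corput's method. For smaller $n$ we treat $n$ tubes at once, and this is the main new step. The mass of a tube is a sum of Hecke operators $\T_h$ applied to an oscillating Poincar\'e series, where $h$ is the determinant of a pair of lattice vectors. By passing to sublattices, somewhat as in Heath-Brown's $q$-analogue of van der Corput's method \cite{hb}, we force $h$ to factor. We then apply Cauchy--Schwarz between the two factors. One side is a twisted geometric analogue of Jutila's mean value theorem \cite{jut}, and the other is a counting problem of Iwaniec--Sarnak type \cite{iwasar}.

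The letter $\ep$ stands for a small positive number whose value may change from line to line. A quantity is \emph{negligible} if it is $O(T^{-A})$ with $A$ as large as we please, and such errors are often omitted. A \emph{bump at scale $\Delta$} is a smooth function supported on an interval of length $O(\Delta)$ whose $j$-th derivative is $O_j(T^\ep(T^\ep/\Delta)^j)$. The letters $U,V$ denote functions of bounded support which satisfy these bounds at scale 1 in each variable.

\section{Preliminaries}

\subsection{Lattices and Hecke operators}
The group $G={\rm SL}(2,\R)$ acts on the right on row vectors, which we identify with complex numbers. The lattices $\Z^2g$ that we consider have $g$ in a fixed compact set. The \emph{height} of a nonzero vector $xg\in\Z^2g$ is the length of the primitive vector of $\Z^2$ proportional to $x$. Distinct directions of height at most $X$ are $\gg X^{-2}$ apart.

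A convex set containing $0$ and two independent points of a planar lattice contains $O(\text{area}/\text{covolume})$ lattice points. So a sector of angle $\beta$ and radius $X$ contains $O(1+\beta X^2)$ primitive vectors of $\Z^2g$, and
\begin{equation}\label{sector}
\sum_{\substack{v\text{ primitive, in a sector of angle }\beta\\ \lambda\le|v|\le T}}|v|^{-2}\ll\beta\log T+\lambda^{-2}.
\end{equation}

For a function $f$ on $\Gamma\backslash G$ put $\T_mf(g)=\sum_\gamma f(\gamma g/\sqrt m)$, where $\gamma$ runs over integer matrices of determinant $m$ modulo $\Gamma$ on the left. These operators are self-adjoint and commute with right translations. A \emph{Hecke polynomial of length $L$} is an operator
\[
\cL=\sum_{m\ll L}\frac{c_m}m\T_m,\qquad c_m\ll T^\ep.
\]
Since $\T_m\T_{m'}=\sum_{d\mid(m,m')}d\,\T_{mm'/d^2}$, a product of Hecke polynomials of lengths $L,L'\le T$ is one of length $LL'$. Removing common factors of the entries, we may also write $\cL$ as a sum over primitive matrices $\gamma$ with coefficients $O(T^\ep/\det\gamma)$.

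\subsection{The approximate functional equation}
The function
\[
\xi(2s)E(gi,s)=\pi^{-s}\Gamma(s)\sum_{0\ne v\in\Z^2g/\pm}|v|^{-2s}
\]
is invariant under $s\mapsto1-s$. Put $s=\frac12+iT$ and $\varepsilon_T=\xi(2s)/|\xi(2s)|$. The usual contour argument \cite[Theorem 5.3]{iwakow} gives, up to a negligible error,
\begin{equation}\label{afe}
f:=\varepsilon_TE_T=F+\overline F,\qquad F(gi)=\sum_{0\ne v\in\Z^2g/\pm}\alpha(|v|),
\end{equation}
where
\[
\alpha(x)=\frac{\varepsilon_T\,x^{-2s}}{\zeta(2s)}\cdot\frac1{2\pi i}\int_{(2)}\frac{\Gamma(s+u)}{\Gamma(s)}(\pi x^2)^{-u}e^{u^2}\frac{du}u.
\]
By Stirling's formula and $1/\zeta(2s)\ll T^\ep$, we may split $\alpha(|v|)$ into $O(\log T)$ pieces
\begin{equation}\label{aN}
a_N(v)=N^{-1}|v|^{-2iT}V(|v|/N),\qquad1\ll N\le T^{1/2+\ep},
\end{equation}
with $V$ supported on $[1,4]$. Moving the contour to $\Re u=-\frac14$ and using Weyl's bound for $\zeta$, we also get
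\begin{equation}\label{mult}
\sum_{d\ge1}\alpha(dx)=\varepsilon_Tx^{-1-2iT}+O(x^{-1/2}T^{-1/12+\ep}).
\end{equation}

Write $z_0=g_0i$. When we move to the point $z$ of the disc centered at $z_0$, the length of $v\in\Z^2g_0$ becomes $|v|_z=|v-z\bar v|(1-|z|^2)^{-1/2}$. With $\theta_v=\arg v$ modulo $\pi$ and $b=e^{2i\theta_v}$, this reads
\[
|v|_z^2=|v|^2e^{\varphi_b(z)},\qquad\varphi_b(z)=\log\frac{|b-z|^2}{1-|z|^2}.
\]
If $z=b(x+iy)$, then
\begin{equation}\label{taylor}
\varphi_b(z)=-2x+2y^2+O(|z|^3).
\end{equation}
Thus $\alpha(|v|_z)$ is $e^{-iT\varphi_b(z)}$ times a function whose derivatives are all $O(T^\ep/|v|)$. We call it a \emph{wave of direction} $b$, and its conjugate a wave of direction $-b$. On the support of $\psi$, the phase of a wave of direction $e$ has gradient $2T(e+O(r))$.

\subsection{The second moment}

\begin{lemma}\label{que}
Let $1\le K\le T^{1/3}$. Let $\phi$ be smooth and supported in a fixed compact subset of $\mathbb H$, and suppose that the $j$-th power of the Laplacian applied to $\phi$ has $L^1$ norm $O_j(K^{2j})$ for all $j\ge0$. Then
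\[
\int\phi\,(|E_T|^2-\sigma_T)\,d\mu\ll K^{1/2}T^{-1/6+\ep}.
\]
\end{lemma}

\begin{proof}
We use Zagier's regularization \cite{zag}, as in \cite{you,hum}. The function
\[
\mathcal R(z)=|E_T(z)|^2-\sigma_T(z)-2\Re\Big(\frac{\xi(1-2iT)}{\xi(1+2iT)}E(z,1-2iT)\Big)
\]
grows only logarithmically in the cusp, and it has integral zero by the Maass--Selberg relation. Its last term has a negligible integral against $\phi$, since $E(z,1\pm2iT)$ has eigenvalue of size $T^2$. We expand $\mathcal R$ spectrally, and for the same reason may restrict to spectral parameters at most $KT^\ep$. Let $u_j$ be an orthonormal basis of Hecke Maass cusp forms, with spectral parameters $t_j$. The unfolding formulas for the triple products (see \cite[Sections 3 and 4]{dk1}), Stirling's formula and the standard lower bounds at the edge of the critical strip show that the coefficients of $u_j$ and of $E(\cdot,\frac12+it)$ in $\mathcal R$ are at most
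\[
\frac{T^\ep|L(\frac12,u_j)L(\frac12+2iT,u_j)|}{(t_jT)^{1/2}}\quad\text{and}\quad\frac{T^\ep|\zeta(\frac12+it)|^2\prod_\pm|\zeta(\frac12+it\pm2iT)|}{((1+|t|)T)^{1/2}}.
\]
For $1\le Y\le T^{1/3+\ep}$, theorems of Jutila \cite{jut} and Iwaniec \cite{iwa} give
\[
\sum_{t_j\le Y}|L(\thalf+2iT,u_j)|^2\ll T^{2/3+\ep},\qquad\int_{-Y}^Y|\zeta(\thalf+it+2iT)|^4dt\ll T^{2/3+\ep}.
\]
The continuous spectrum is now acceptable by H\"older's inequality, the fourth moment of $\zeta$, and the trivial bound $E(z,\frac12+it)\ll(1+|t|)^{1/2+\ep}$. For the cusp forms, by Cauchy--Schwarz on dyadic ranges, it is enough to have
\begin{equation}\label{pre}
\sum_{t_j\le Y}L(\thalf,u_j)^2|u_j(z)|^2\ll Y^2T^\ep.
\end{equation}
By the approximate functional equation we may replace $L(\frac12,u_j)$ by the eigenvalue on $u_j$ of a Hecke polynomial $\cL$ of length $YT^\ep$. Apply $\cL$ to the periodized, $L^1$-normalized indicator of the ball of radius $1/(10Y)$ about $z$. By Bessel's inequality, the left side of \eqref{pre} is $\ll T^\ep Y^2\sum1/\det\gamma$, summed over integer matrices with $0<\det\gamma\le Y^2T^\ep$ and $d(\gamma z,z)\ll1/Y$. Those with $\det\gamma\le X^2$ have size $O(X)$ and lie within $O(X/Y)$ of a plane, so they number $O(X^2(1+X/Y)^2)$. This proves \eqref{pre}.
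\end{proof}

\section{The main term}

\subsection{Pairing the waves}
Let $n_0\asymp T^{1/30}$ be a power of 2, and let $\{w_I\}$ be a smooth partition of unity on $\R/\pi\Z$ formed by the translates by $\frac\pi{n_0}\Z$ of a bump at scale $1/n_0$. If $H$ is the part of $F$ coming from some set of vectors, let $H[w]$ be the same sum with the weight $w(\theta_v)$ inserted, and put
\[
\|H\|_*^4=\sum_I\big\langle|H[w_I]|^4\big\rangle.
\]
Let $K_0=T^{8/25}$. Let $\Pi$ be a smooth radial Fourier multiplier on the $z$-plane, with values in $[0,1]$, which is 1 for frequencies $|\nu|\le K_0$ and 0 for $|\nu|\ge2K_0$. Define
\[
\mathcal C(f_1,f_2,f_3,f_4)=\langle f_1f_2f_3f_4\rangle-\sum\int\Pi(\psi f_i f_j)\,\Pi(\psi f_kf_l)\,dz,
\]
where the sum is over the three ways of splitting $\{1,2,3,4\}$ into pairs.

\begin{lemma}\label{pair}
If $f_1,\dots,f_4$ are waves of directions $e_1,\dots,e_4$, then $\mathcal C(f_1,\dots,f_4)$ is negligible unless every $e_i$ is within $O(1/n_0)$ of $\pm e_1$.
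\end{lemma}

\begin{proof}
Integration by parts shows that $\Pi(\psi f_if_j)$ is negligible unless $e_i+e_j\ll r$, and that $\langle f_1f_2f_3f_4\rangle$ is negligible unless $\sum e_i\ll r$. In the latter case
\[
|e_1+e_2|^2+|e_1+e_3|^2+|e_2+e_3|^2=4+O(r),
\]
so some two directions have a sum $s$ with $|s|\ge1$. They are the roots of $X^2-sX+s/\bar s$. The negatives of the other two are the roots of a polynomial which differs from this by $O(r)$. So after relabeling we may assume in all cases that $e_1+e_2$ and $e_3+e_4$ are $O(r^{1/2})$.

Suppose that $e_3$ is at distance at least $1/n_0$ from $\pm e_1$. The other two pairings are then negligible. We claim that for $|\nu|\ge K_0$, the Fourier transform of $\psi f_1f_2$ is $O((T|\nu|)^{-A})$ outside the double cone of half-angle $1/(10n_0)$ about the line $ie_1\R$. The same applies to $\psi f_3f_4$ with $ie_3\R$. The two cones are disjoint, so the lemma follows from Plancherel's formula.

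The phase of $f_1f_2$ is either $T(\varphi_b-\varphi_{b'})$ with $b'$ near $b$, or $\pm T(\varphi_b+\varphi_{b'})$ with $b'$ near $-b$. In the first case it is zero or a multiple of $u=(\varphi_b-\varphi_{b'})/|b-b'|$. In the second it is a constant plus $\pm2T\log\cosh u$, where $u$ is the signed distance to the geodesic joining $b$ and $b'$. In both cases $u$ has bounded derivatives and $\nabla u=\pm2ie_1+O(r^{1/2})$. By Fourier inversion in $u$, at a polynomial cost, we may replace the oscillating factor by $e^{i\lambda u}$ with $\lambda$ real. Outside the cone we have $|\lambda\nabla u-\nu|\gg(|\lambda|+|\nu|)/n_0$, so each integration by parts gains a factor $T^\ep n_0/(r|\nu|)$. Since $\frac1{30}+\frac27<\frac8{25}$, the claim follows.
\end{proof}

Group the waves using the $w_I$. By the lemma, each choice of the first arc leaves $O(1)$ choices for the others. So for any four parts $H_i$ of $F$, H\"older's inequality gives
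\begin{equation}\label{cont}
\mathcal C(H_1+\overline H_1,\dots,H_4+\overline H_4)\ll\prod_i\|H_i\|_*.
\end{equation}
Write $F=F_1+F_2+F_3$, according as the height of $v$ is at most $T^{1/100}$, between $T^{1/100}$ and $T^{1/7}$, or greater than $T^{1/7}$. In Section \ref{errors} we will prove
\begin{equation}\label{goal}
\|F_2\|_*^4+\|F_3\|_*^4\ll T^{-\kappa/4+\ep}.
\end{equation}
Let us first see that this gives Theorem \ref{smooth}.

\subsection{Vectors of small height}
The directions in $F_1$ are $\gg T^{-1/50}$ apart, so each $w_I$ sees at most one of them, and $\|F_1\|_*\ll1$ by \eqref{mult}. By \eqref{cont} and \eqref{goal}, we may replace $f$ by $F_1+\overline F_1$ in $\mathcal C(f,f,f,f)$ with an error $O(T^{-\kappa/16+\ep})$. By Lemma \ref{pair}, what remains is a sum over $O(T^{1/50})$ clusters. A cluster consists of a single primitive vector, or of two with $b'=-b+O(1/n_0)$. By \eqref{mult}, its contribution to $F_1+\overline F_1$ is
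\[
2A\cos(T\varphi_b+c)+2A'\cos(T\varphi_{b'}+c')+O(T^{-1/12+\ep}),
\]
where $c,c'$ are constants, $A=|v|_z^{-1}$, and $A'$ is $|v'|_z^{-1}$ or $0$.

The square and the fourth power of this expression involve phases $T(k\varphi_b+k'\varphi_{b'})$. By \eqref{taylor}, such a phase has $x$-derivative $\gg T$ if $k\ne k'$, and second $y$-derivative $\gg T$ if $k=k'\ne0$. By the derivative tests, its average against $\psi^2$ or against the kernel of $\Pi$ saves a factor $O(K_0T^{-1/2})$. So only $k=k'=0$ matters, and the cluster contributes the average of
\[
6A^4+24A^2A'^2+6A'^4-3(2A^2+2A'^2)^2=-6A^4-6A'^4.
\]
Summing over the clusters and completing the sum, we obtain
\[
\langle f^4\rangle-3\int|\Pi(\psi f^2)|^2dz=-6\langle E(\cdot,2)\rangle+O(T^{-\kappa/16+\ep}).
\]
Finally, Lemma \ref{que} with $K=K_0$ gives $\Pi(\psi f^2)=\psi\sigma_T+O(r^{-1}T^{-1/150+\ep})$ for $|z|\le2r$. The region $|z|>2r$ is negligible, by the decay of the kernel of $\Pi$. Hence $\int|\Pi(\psi f^2)|^2dz=\langle\sigma_T^2\rangle+O(T^{-1/150+\ep})$, and Theorem \ref{smooth} follows.

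\section{The error terms}\label{errors}

\subsection{Reduction to tubes}

\begin{lemma}\label{whitney}
Let $H$ be a part of $F$. For each power of two $n$ with $n_0\ll n\le(Tr)^{1/2}$, choose $K=K(n)$ in $[1/r,n/r]$. Then for one such $n$ there are bumps $w_\theta$ at scale $K/T$, centered at $K/T$-separated points $\theta$, such that
\begin{equation}\label{square}
\|H\|_*^4\ll T^\ep\frac n{Kr}\sum_{\tau\in\frac\pi n\Z/\pi\Z}\langle S_\tau^2\rangle,\qquad S_\tau=\sum_{\theta-\tau\ll1/n}|H[w_\theta]|^2.
\end{equation}
\end{lemma}

\begin{proof}
Write $H[w_I]^2$ as a sum over pairs of vectors, with angles $\theta_1,\theta_2$. By a smooth partition we may restrict to $|\theta_1-\theta_2|\asymp1/n$, or to $|\theta_1-\theta_2|\ll1/n$ for the largest $n$. Partition $\theta_1$ and $\theta_2$ further at scale $K/T\le1/n$, and call the pieces $H_{\theta,\theta'}$.

Put $s=b_1+b_2=2\cos(\theta_1-\theta_2)e^{i(\theta_1+\theta_2)}$. Then
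\[
\varphi_{b_1}+\varphi_{b_2}=\log|z^2-sz+s/\bar s|^2-2\log(1-|z|^2)
\]
depends smoothly on $s$. For two pairs, the difference of these functions has gradient of size $|s-s'|$ and all derivatives $O(|s-s'|)$. So the pairs are orthogonal with respect to $\langle\cdot\rangle$, up to a negligible error, unless $|s-s'|\le T^\ep/(Tr)$. This condition determines $\theta_1+\theta_2$ to within $T^\ep/(Tr)$, and $|\theta_1-\theta_2|$ to within $T^\ep n/(Tr)$. Each piece therefore interacts with $O(T^\ep n/(Kr))$ others, and
\[
\Big\langle\Big|\sum H_{\theta,\theta'}\Big|^2\Big\rangle\ll T^\ep\frac n{Kr}\sum\big\langle|H_{\theta,\theta'}|^2\big\rangle.
\]
Separate $\theta_1$ from $\theta_2$ in the weight of each piece by a Fourier series, whose coefficients decay rapidly and uniformly. Summing over $\theta,\theta'$ and $I$, and using $2xy\le x^2+y^2$, gives \eqref{square}.
\end{proof}

This already settles $F_2$. Take $K=n/r$, so that $K/T\le T^{-5/14}$ and each $w_\theta$ sees at most one direction of height at most $T^{1/7}$. By \eqref{sector} we have $S_\tau\ll T^{-1/50+\ep}$ and $\sum_\tau S_\tau\ll T^\ep$. Hence $\|F_2\|_*^4\ll T^{-1/50+\ep}$.

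From now on $H=F_3$, and a star on a sum restricts it to vectors of height greater than $T^{1/7}$. Fix nonnegative $\eta,\omega\in C_c^\infty(\R)$ with $\int\eta=1$, where $\omega$ is even, nonincreasing on $[0,\infty)$, and equal to 1 on a sufficiently long interval about $0$. Define
\begin{equation}\label{Mdef}
M_{K,n}(g)=\frac TK\int\omega(n\phi)\Big|\sideset{}{^*}\sum_{v\in\Z^2g}\alpha(|v|)\,\eta\Big(\frac TK(\arg v-\phi)\Big)\Big|^2d\phi.
\end{equation}
This measures the mass in a tube of width $1/K$ carried by waves within angle $1/n$ of its axis. If $Kn\le T$ and $\alpha$ is replaced by a piece $a_N$, then opening the square gives $N^{-2}\sum^*_{v,w}\Psi_N(v,w)$, where
\begin{equation}\label{kernel}
\Psi_N(v,w)=|w/v|^{2iT}\,U\Big(\log\frac{|v|}N,\ \log\frac{|w|}N,\ n\arg v,\ \frac TK\arg\frac wv\Big).
\end{equation}

Let $k_\tau\in G$ be the rotation $v\mapsto e^{-i\tau}v$, and let $u_s=\left(\begin{smallmatrix}1&0\\s&1\end{smallmatrix}\right)$ and $d_t={\rm diag}(e^t,e^{-t})$. For $|z|\le r$ there is a unique element
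\begin{equation}\label{frame}
g(z,\tau)=g_0k_\tau u_sd_t
\end{equation}
that maps $i$ to the point $z$, and it has $s,t\ll r$. We claim that
\begin{equation}\label{major}
S_\tau(z)\ll T^\ep M_{KT^{-\ep},n}(g(z,\tau)).
\end{equation}
In the lattice $\Z^2g(z,\tau)$, the vector corresponding to $v$ has length $|v|_z$. Its argument is a smooth function of $\theta_v-\tau$, vanishing at $0$ and with derivative $\asymp1$. So $w_\theta$ becomes a bump $w$ at scale $K/T$ in the new argument. With $\Delta=KT^{-1-\ep}$, Taylor's formula writes $w$, up to a negligible error, as the convolution of $\Delta^{-1}\eta(\cdot/\Delta)$ with a finite combination $\sum c_j\Delta^jw^{(j)}$. Applying Cauchy--Schwarz and summing over $\theta$ gives \eqref{major}.

We need the following two estimates.

\begin{prop}\label{hecke}
{\rm(i)} If $\log T\le n\le T^{2/7}$ and $1\le K\le T^{1/3}$, then $M_{K,n}(g)\ll T^\ep n^{-1/2}$.

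{\rm(ii)} Let $n\ge T^{1/50}$ be an integer and $n^{3/2}\le K\le(Tn)^{1/3}$, so that $n\le T^{2/7}$. Take at most $n$ elements $g_i=g_0k_{\tau_i}u_{s_i}d_{t_i}$ with $\tau_i\in\frac\pi n\Z\cap[0,\pi)$ and $s_i,t_i\ll n/K$. Suppose that $|s_i-s_j|\ge1/K$ whenever $i\ne j$ and $\tau_i=\tau_j$. Then
\[
\sum_iM_{K,n}(g_i)^2\ll T^\ep.
\]
\end{prop}

\begin{prop}\label{vdc}
Let $T^{1/2}\le K\le T^{9/14}$, $0<\delta\le\frac1{60}$ and $n\ge K^{1/2}T^\delta$. Let $\lambda$ be the length of the shortest nonzero vector of $\Z^2g$ within angle $T^{-1/60}$ of a coordinate axis. Then
\[
M_{K,n}(g)\ll T^\ep(T^{-\delta}+\lambda^{-2}).
\]
\end{prop}

\begin{proof}[Proof of \eqref{goal} for $F_3$]
We first note that for any arc $I$ of length $O(1/m)$, where $\log T\le m\le T^{2/7}$, we have
\begin{equation}\label{mass}
\sum_{\theta\in I}\big\langle|F_3[w_\theta]|^2\big\rangle\ll T^\ep m^{-1/2}.
\end{equation}
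Indeed, waves whose directions differ by more than $T^\ep/(Tr)$ are essentially orthogonal, so we may subdivide the $w_\theta$ into bumps at scale $1/(Tr)$. Then \eqref{major} with $K=1/r$ and Proposition \ref{hecke}(i) apply. In particular $\sum_\tau\langle S_\tau\rangle\ll T^\ep$.

Suppose that $n\le T^{2/7-\kappa/2}$. In Lemma \ref{whitney} we take $K=\min(n/r,(Tn)^{1/3})$, so that $KT^{-\ep}\ge n^{3/2}$. For each $\tau$, cut the disc $|z|\le r$ into strips on which the coordinate $s$ of \eqref{frame} ranges over an interval of length $1/K$. Each strip has mass $O(1/(Kr))$ with respect to $\langle\cdot\rangle$. Order all the strips, for all $\tau$ together, by the supremum of $S_\tau$. By \eqref{major} and Proposition \ref{hecke}(ii), applied to $O(T^\ep)$ separated subfamilies, the squares of the $n$ largest suprema sum to $O(T^\ep)$. All the other suprema are therefore $O(T^\ep n^{-1/2})$. So the right side of \eqref{square} is
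\[
\ll T^\ep\frac n{Kr}\Big(\frac1{Kr}+\frac1{n^{1/2}}\Big)\ll T^{-\kappa+\ep},
\]
because $n^{1/2}/(Kr)=\max(n^{-1/2},n^{1/6}T^{-1/3}r^{-1})\ll T^{-\kappa}$.

Suppose that $n>T^{2/7-\kappa/2}$. We take $K=n/r$, and Proposition \ref{vdc} applies with $\delta=\kappa/4$. It gives $S_\tau\ll T^\ep$ for all $\tau$. It gives $S_\tau\ll T^{-\delta+\ep}$ unless $\tau$ or $\tau+\frac\pi2$ is within $O(T^{-1/60})$ of a direction of height $O(T^\delta)$. The exceptional $\tau$ lie in $O(T^{2\delta})$ arcs of length $O(T^{-1/60})$. By \eqref{mass}, the right side of \eqref{square} is $\ll T^{-\delta+\ep}+T^{2\delta-1/120+\ep}\ll T^{-\kappa/4+\ep}$.
\end{proof}

It remains to prove the two propositions. In the next two subsections we assume that $1\le K\le T^{1/2}$ and $\log T\le n\le T^{1/2}$, and we put
\[
Y^2=K\max(K,n),\qquad\ell=\min(1,n/K).
\]

\subsection{The mean square of a Poincar\'e series}
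Give the element of $G$ with rows $v,w$ the coordinates $z=x+iy=w/v\in\mathbb H$ and $\theta=\arg v$. Haar measure is $d\mu(z)\,d\theta$. Let $\mathcal F(K,n)$ be the class of functions
\[
\Psi=|z|^{2iT}\,U\big(\log x,\ \log(Ty/K),\ n\theta\big),
\]
extended by zero to $x\le0$. Put $\cP_\Psi(g)=\sum_{\gamma\in\Gamma}\Psi(\gamma g)$.

\begin{lemma}\label{poincare}
If $\Psi\in\mathcal F(K,n)$ and $\cL$ is a Hecke polynomial of length $L\le T^{1/2}$, then
\[
\|\cL\cP_\Psi\|_{L^2(\Gamma\backslash G)}^2\ll\frac{T^{1+\ep}}{Kn}\Big(1+\frac{L^2T}{Y^3}\Big).
\]
\end{lemma}

\begin{proof}
Since $\cL^*\cL$ has length $L^2$, it suffices after unfolding to prove for $m\ll T$ that
\begin{equation}\label{orbital}
\sum_{\det\gamma=m}|I(\gamma)|\ll\frac{T^{1+\ep}}{Kn}\Big(1+\frac{mT}{Y^3}\Big),\qquad I(\gamma)=\int_G\Psi(\gamma g/\sqrt m)\overline{\Psi(g)}\,dg.
\end{equation}
Label the entries of $\gamma$ so that it sends $(z,\theta)$ to $(z',\theta+\arg(cz+d))$, where $z'=\frac{az+b}{cz+d}$. The $O(T^\ep)$ matrices with $b=c=0$ give the first term of \eqref{orbital} trivially. For the others put $C=(|b|+|c|)/\sqrt m$.

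On the support of the integrand we have $|az+b|\asymp|cz+d|\asymp\sqrt m$, and the arguments of $z$, $az+b$ and $cz+d$ are $O(1/n)$. In particular $a,d\ll(1+C)\sqrt m$. The phase is $2T\Re\Phi(z)$, where $\Phi=\log(z'/z)$. With $D=m/((az+b)(cz+d))$, so that $|D|\asymp1$, we compute
\begin{equation}\label{derivs}
\Phi'=D-\frac1z=-\frac c{cz+d}-\frac b{z(az+b)},\qquad\Phi''=-\frac{2cD}{cz+d}-\Big(D+\frac1z\Big)\Phi'.
\end{equation}
Hence $|\Phi'|+|\Phi''|\gg C$, while the imaginary parts of $\Phi'$ and $\Phi''$ are $O(C/n)$. So $|\Re\Phi'|+|\Re\Phi''|\gg C$. These real parts are rational functions of $x$ of bounded degree, and the amplitude has total variation $O(T^\ep)$ in $x$. The first and second derivative tests, on $O(1)$ intervals, give
\begin{equation}\label{Ibound}
I(\gamma)\ll\frac{T^{1+\ep}}{Kn}(TC)^{-1/2}.
\end{equation}

We next show that $I(\gamma)$ is negligible unless $C\le T^{1+\ep}/Y^2$. We may suppose that $C$ is large. From $a=cz'+m/(cz+d)$ we get $a,b\ll|c|+\sqrt m$, and so $|c|\asymp C\sqrt m$. The condition $\arg(cz+d)\ll1/n$ now gives $Cy\ll1/n$, that is, $C\ll T/(Kn)$. By \eqref{derivs}, $\Re\Phi''$ has constant sign and size $C$ on the segment from $x$ to $x+iy$. As $\Phi'(x)$ is real, it follows that $|\partial_y\Re\Phi|=|\Im\Phi'|\asymp Cy$. We also have $y^j\Phi^{(j)}\ll y^jC^{j-1}\ll Cy^2$ for $j\ge2$, and the amplitude is a bump at scale $K/T$ in $y$. So integration by parts in $y$ restricts us to $TC(K/T)^2\le T^\ep$, as required.

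By the divisor bound applied to $ad=m+bc$, there are $O(T^\ep mC^2)$ relevant matrices in each dyadic range of $C$. This includes the case $bc=-m$, which forces $C\ge2$ and gives $O(T^\ep C\sqrt m)$ matrices. Summing \eqref{Ibound} over $C\le T^{1+\ep}/Y^2$ gives the second term of \eqref{orbital}.
\end{proof}

\subsection{Hecke translates of tubes}
Let
\[
\mathcal U=\{u_sd_tk_\phi:\ |s|\le1/K,\ |t|\le\ell,\ |\phi|\le1/n\},
\]
a set of volume $\asymp Y^{-2}$.

\begin{lemma}\label{count}
Let $\cL$ be a Hecke polynomial of length $L\le KT^\ep$, and let $f\in L^2(\Gamma\backslash G)$.

{\rm(i)} We have $\int_{g\mathcal U}|\cL f|^2\ll T^\ep\|f\|^2$.

{\rm(ii)} Let $n\le K$ be an integer. Take at most $n$ elements $g_i=g_0k_{\tau_i}u_{s_i}d_{t_i}$ with $\tau_i\in\frac\pi n\Z\cap[0,\pi)$ and $s_i,t_i\ll n/K$. Suppose that at most $R$ of them have a given $\tau_i$ and have $s_i$ in a given interval of length $1/K$. Then
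\[
\sum_i\int_{g_i\mathcal U}|\cL f|^2\ll T^\ep\Big(R\Big(1+\frac{n^3}{K^2}\Big)+\frac{nL^2}{K^2}\Big)\|f\|^2.
\]
\end{lemma}

\begin{proof}
In (i) we take a single $g_1=g_0=g$. Let $\chi$ be the sum of the indicators of the sets $g_i\mathcal U$. Compose the map $f\mapsto\chi^{1/2}\cL f\in L^2(G)$ with its adjoint, and apply Schur's test with weight $\chi^{1/2}$. This bounds the square of its norm by
\begin{equation}\label{schur}
T^\ep\sup_{g'}\ \max_{1\le X\ll L}X^{-2}\mathcal N(X).
\end{equation}
Here $g'$ lies in the support of $\chi$, and $\mathcal N(X)$ counts the pairs $(i,\gamma)$ with $\gamma$ primitive, $m=\det\gamma\in[1,X^2]$ and $\gamma g'/\sqrt m\in g_i\mathcal U$.

The lattice $\mathcal M=g_0^{-1}M_2(\Z)g'$ and its dual $\mathcal M^*$ have covolume 1 and no short vectors. If $(i,\gamma)$ is counted, then multiplying out shows that $k_{\tau_i}^{-1}g_0^{-1}\gamma g'=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ satisfies
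\begin{equation}\label{body}
a\ll X,\qquad b\ll X/n,\qquad a-d\ll X\ell,\qquad b+c-s_ia\ll X/K.
\end{equation}
So $g_0^{-1}\gamma g'$ lies in $X\mathcal B_i$, where $\mathcal B_i$ is a symmetric convex body of volume $\asymp Y^{-2}$. For (i) it is enough to note that
\[
\mathcal N(X)\ll X(1+X/n)(1+X\ell)(1+X/K)\ll T^\ep X^2.
\]

For (ii) we have $Y=K$ and $\ell=n/K$. Recall that a symmetric convex body $\mathcal B$ with successive minima $\lambda_j$ satisfies
\begin{equation}\label{mink}
\#(\mathcal M\cap\mathcal B)\asymp\prod_j\max(1,\lambda_j^{-1})\asymp\vol(\mathcal B)\,\#(\mathcal M^*\cap\mathcal B^\circ),
\end{equation}
by the theorems of Minkowski and Mahler, where $\mathcal B^\circ$ is the polar body. Let $X_0$ be a large constant times $n$. We consider three ranges.

\emph{The range $X\ge X_0$.} If $\Xi\in\mathcal M^*$ lies in the polar of $X\mathcal B_i$, then
\[
k_{\tau_i}^{-1}\Xi=\begin{pmatrix}y_1+y_3-s_iy_4&y_2+y_4\\y_4&-y_3\end{pmatrix}
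\]
with $y_1\ll1/X$, $y_2\ll n/X$, $y_3\ll K/(nX)$ and $y_4\ll K/X$. The quantities $y_1,y_2,s_iy_4$ are less than any prescribed constant, by the choice of $X_0$. Therefore $\Xi$ is close to the plane of symmetric matrices of trace zero, which is preserved by $k_{\tau_i}$. There are $O(Z^2)$ such $\Xi\ne0$ with $\|\Xi\|\asymp Z$, and for these $1\ll Z\asymp|y_3|+|y_4|\ll K/X$.

Fix such a $\Xi$. Its second column has length $\asymp Z$, and $k_{\tau_i}^{-1}$ rotates it to a vector with lower entry $O(K/(nX))$. This leaves $O(K/(XZ))$ values of $\tau_i$. Given $\tau_i$, the numbers $y_3$, $y_4$ and $y_1-s_iy_4$ are determined. If $|y_4|\ge|y_3|$, this confines $s_i$ to an interval of length $O(1/(XZ))$. Otherwise $Z\ll K/(nX)$, and the hypothesis $s_i\ll n/K$ does the same. So $\Xi$ occurs for $O(RK^2/(XZ)^2)$ indices $i$. Summing \eqref{mink} over $i$, and including $\Xi=0$, we get
\begin{equation}\label{large}
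\mathcal N(X)\le\sum_i\#(\mathcal M\cap X\mathcal B_i)\ll\frac{nX^4}{K^2}+RX^2\log T.
\end{equation}

\emph{The range $n^{1/2}\le X\le X_0$.} If the lattice points of $X\mathcal B_i$ are collinear, at most two are primitive. If not, the first relation in \eqref{mink} shows that their number is $\ll(X/X_0)^2\#(\mathcal M\cap X_0\mathcal B_i)$. So by \eqref{large},
\[
\mathcal N(X)\ll n+X^2(n^3/K^2+R\log T).
\]

\emph{The range $X\le n^{1/2}$.} By \eqref{body}, all the bodies $X\mathcal B_i$ lie within $O(X\ell)$ of the plane spanned by the rotations. So there are $O(X^2(1+X\ell)^2)=O(X^2(1+n^3/K^2))$ possible $\gamma$. Each is counted for $O(R)$ indices, since the second column of $g_0^{-1}\gamma g'/\sqrt m$ determines $\tau_i$ to within $O(1/n)$, and then $s_i$ is determined to within $O(1/K)$.

Inserting the three bounds into \eqref{schur} completes the proof.
\end{proof}

\subsection{Sublattices: proof of Proposition \ref{hecke}}
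In case (i) put $k=0$ and $Q=1$. In case (ii) let $k$ be a large fixed integer and put $Q=n^{1/2}=P^k$. Since $M_{K,n}^{1/2}$ is a norm in the coefficients, we may replace $\alpha$ by a piece $a_N$.

For a sublattice $\Lambda$ of $\Z^2g$, let $\Theta_N(\Lambda)$ be the inner sum of \eqref{Mdef} taken over $\Lambda$. A vector of $\Lambda$ lies in exactly one sublattice of prime index $p$, unless it lies in $p\Lambda$, in which case it lies in all $p+1$. The height and the factor $\eta$ depend only on the direction of the vector. So by \eqref{aN},
\begin{equation}\label{split}
\sum_{[\Lambda:\Lambda']=p}\Theta_N(\Lambda')=\Theta_N(\Lambda)+p^{-2iT}\Theta_{N/p}(\Lambda).
\end{equation}
Average this over the primes $p\in[P,2P]$ and write the right side as $(1+\mathcal S)\Theta_N$. Iterating $k$ times gives
\[
(1+\mathcal S)^k\Theta_N(\Z^2g)=\sum_{\Lambda}c(\Lambda)\Theta_N(\Lambda),
\]
where $c(\Lambda)\ge0$, $\sum c(\Lambda)\ll Q$, and each $\Lambda$ has index $q=p_1\cdots p_k\asymp Q$. The operator $\mathcal S$ shortens the sum by a fixed power of $T$, so a bounded power of it kills $\Theta_N$. Thus $\Theta_N=\sum_j\binom{-k}j(1+\mathcal S)^k\mathcal S^j\Theta_N$ with boundedly many terms. By the triangle inequality and Cauchy--Schwarz, it suffices to prove the proposition, for all $N\le T^{1/2+\ep}$, with $M_{K,n}(g)$ replaced by
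\begin{equation}\label{amplified}
\frac Q{N^2}\sum_\Lambda c(\Lambda)\sideset{}{^*}\sum_{v,w\in\Lambda}\Psi_N(v,w).
\end{equation}
A contribution of size $O(T^\ep Q/n)$ to \eqref{amplified} is acceptable in both cases.

\emph{Parallel pairs.} Let $v_0\in\Z^2g$ be primitive. The argument for \eqref{split} shows that $\sum_{d\le X}\sum_{\Lambda\ni dv_0}c(\Lambda)\le2^kX$. So the pairs of multiples of $v_0$ contribute $O(T^\ep Q|v_0|^{-2})$. By \eqref{sector}, the total is $O(T^\ep Q(1/n+T^{-2/7}))$, which is acceptable.

\emph{Removing the star.} In the remaining pairs we wish to restore the vectors of height at most $T^{1/7}$. Only $O(T^{2/7}/n)$ directions are involved. The independent pairs that use a given one lie in a sector of area $O(N^2K/T)$, so each $\Lambda$ contains $O((N^2K/(TQ))^2)$ of them. Their total contribution is
\[
\ll T^\ep\,\frac Qn\cdot\frac{K^2}{QT^{5/7}}.
\]
This is acceptable, since $K^2/Q\le T^{2/3}n^{1/6}\le T^{5/7}$.

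\emph{Independent pairs.} By symmetry we may take $\det(v,w)>0$. Then $v,w$ is an oriented basis of a sublattice of $\Lambda$ of some index $h$, and $\det(v,w)=qh\ll N^2K/T$. Localize smoothly to $qh\asymp N^2K_1/T$, where $K_1\ll K$. If $K_1<1$ then $qh\ll T^\ep$, so we are in case (i), and the trivial bound $O(T^\ep/n)$ suffices. Assume that $K_1\ge1$. Divide $v$ and $w$ by $(qh)^{1/2}$ and separate the variable $qh$ in \eqref{kernel} by Mellin inversion. The contribution to \eqref{amplified} becomes an integral over $|t|\le T^\ep$ of functions
\[
\mathcal E(g)=\frac{K_1}T\,\mathcal A^k\mathcal H\,\cP_\Psi(g),\qquad\Psi\in\mathcal F(K_1,n).
\]
Here $\mathcal A$ is the average of $p^{-it}\T_p$ over $p\in[P,2P]$, and $\mathcal H=H^{-1}\sum_{h\asymp H}h^{-it}\T_h$ with $H=N^2K_1/(TQ)\le T^\ep K_1/Q$. These are Hecke polynomials of lengths $P$ and $H$. For any $0\le j\le k$ we can therefore factor $\mathcal A^k\mathcal H=\cL_2\cL_1$, with lengths $L_1=P^j$ and $L_2=T^\ep K_1/L_1$.

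Define $Y,\ell,\mathcal U$ with $K_1$ in place of $K$. The class $\mathcal F(K_1,n)$ is preserved by the right derivatives $K_1^{-1}\partial_s$, $\ell\partial_t$ and $n^{-1}\partial_\phi$ along $u_s$, $d_t$ and $k_\phi$. To see this, note that the derivatives of $(\log|v|,\arg v)$ along the three flows are
\[
(\sin\theta\cos\theta,-\sin^2\theta),\qquad(\cos2\theta,-\sin2\theta),\qquad(0,-1),
\]
where $\theta=\arg v\ll1/n$, and that $\arg(w/v)\ll K_1/T$. The one-dimensional Sobolev inequality, applied along the three flows in turn, now bounds $|\mathcal E(g)|^2$ by $O(1)$ terms of the form
\[
\frac{K_1^2Y^2}{T^2}\int_{g\mathcal U}|\cL_2\cL_1\cP_\Psi|^2,\qquad\Psi\in\mathcal F(K_1,n).
\]
We apply Lemma \ref{count} to $\cL_2$ and Lemma \ref{poincare} to $\cL_1$. Since $K_1\le Y$, we obtain
\begin{equation}\label{key}
\sum_i|\mathcal E(g_i)|^2\ll\frac{T^\ep}n\Big(\frac{Y^3}T+L_1^2\Big)W,
\end{equation}
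where $W$ is the factor supplied by Lemma \ref{count}.

If $K_1\ll T^{1/3}$, then $Y\ll T^{1/3}$. We take $L_1=1$ and a single point, so that $W=1$, and get $\mathcal E(g)\ll T^\ep n^{-1/2}$. This proves (i), and it also suffices for this range of $K_1$ in (ii).

In the remaining range of (ii) we have $n\le K_1=Y$. The hypothesis of Lemma \ref{count}(ii) holds with $R\asymp K/K_1$. The assumptions $n^3\le K^2$ and $K^3\le Tn$ give
\[
W\ll T^\ep(R^3+n/L_1^2),\qquad1\ll Y^3/T\ll n/R^3.
\]
Choose $j$ so that $L_1^2$ is within a factor $O(P^2)$ of $n/R^3$. Then \eqref{key} is $O(T^\ep P^2)$. Since $P^2\le T^{1/k}$ and $k$ is arbitrary, this proves (ii). \qed

\subsection{Differencing: proof of Proposition \ref{vdc}}
Put $J=K^{1/2}$, so that $T^{1/4}\le J\le T^{9/28}$. Since $M_{K,n}$ decreases with $n$, we may take $n=JT^\delta$. Then $n^2J\le T$ and $Kn\le T$.

For each $\phi$ in \eqref{Mdef}, the inner sum runs over a sector of angle $O(K/T)$. Sums involving only one direction per sector contribute $O(T^\ep\sum|v_0|^{-2})$ in total, where $v_0$ runs over primitive vectors with $\arg v_0\ll1/n$. This is acceptable by \eqref{sector}. In particular we may drop the star, since $K/T\le T^{-5/14}$. Replace $\alpha$ by $a_N$ and put
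\[
A=N/J,\qquad B=NK/T,\qquad\rho^2=AB=N^2J/T.
\]
By the same remark, we need only consider those $\phi$ for which the sector, enlarged by a constant factor, contains two independent vectors of length $O(N)$. It then contains $O(J\rho^2)$ vectors. If $\rho\le1$, the trivial bound is $O(T^\ep J\rho^2/n)$, which suffices. So let $\rho>1$, and note that $\rho\le N/n$.

By Minkowski's theorem there is a set $\mathcal D$ of $\lceil\rho^2\rceil$ lattice points with real part $O(A)$ and imaginary part $O(B)$. As $A/n\le B$, shifting by $\mathcal D$ keeps us within the enlarged sector. Average the inner sum over these shifts, apply Cauchy--Schwarz, extend to all $\phi$ by positivity, and integrate. We get the bound
\begin{equation}\label{diff}
\frac J{N^2}\sum_{h\in\mathcal D-\mathcal D}c_h\Big|\sum_v\Psi_N(v,v+h)\Big|,\qquad0\le c_h\le1,\quad\sum_hc_h\ll\rho^2.
\end{equation}
Since $N\ge n$, the term $h=0$ is $O(T^\ep J/n)=O(T^{-\delta+\ep})$.

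Now let $|h|\asymp m$, where $1\ll m\ll A$. The amplitude of $\Psi_N(v,v+h)$ varies in $v$ on a scale at least $\min(N/n,JB)\ge\rho$. The phase $2T\log|1+h/v|$ has $j$-th derivatives $O(TA/N^{j+1})=O(\rho^{-j})$ for $j\ge2$. Localize $v$ smoothly to a disc of radius $\rho$, apply Poisson summation, and integrate over the center $u$ of the disc. The dual of $\Z^2g$ is $i\Z^2g$. So the sum over $v$ is at most $T^\ep$ times the sum over $\nu\in\Z^2g$ of the area of the set
\[
\Big\{u:\ |u|\asymp N,\ \ \arg u\ll\frac1n,\ \ \Big|\frac{Th}{\pi u(u+h)}-i\bar\nu\Big|\le\frac{T^\ep}\rho\Big\}.
\]
Put
\[
m'=\frac{Tm}{N^2},\qquad\beta=\frac1{\rho m'}=\frac\rho{Jm},\qquad\beta^*=\max(\beta,1/n).
\]
We have $m\le T^\ep m'$ and $\beta\ll T^\ep J^{-1/2}$. In the set above, $u(u+h)$ is determined up to a relative error $T^\ep\beta$, so its area is $O(T^\ep N^2\beta\min(\beta,1/n))$. Moreover the set is empty unless
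\begin{equation}\label{angles}
|\nu|\asymp m',\qquad\arg h+\arg\nu=\tfrac\pi2+O(T^\ep\beta^*).
\end{equation}

We count the pairs $(h,\nu)$ satisfying \eqref{angles}, with weight $c_h$. Divide the range of $\arg h$ into arcs $I$ of length $\beta^*$. Each confines $\arg\nu$ to an arc $I'$ of length $T^\ep\beta^*$. Let $\lambda_I$ and $\lambda_{I'}$ be the lengths of the shortest vectors in the two sectors. There are $O(m^2\beta^*+m/\lambda_I)$ choices for $h$, and $O(T^\ep m'^2\beta^*+m'/\lambda_{I'})$ for $\nu$. The arcs with $m'\beta^*\ge1/\lambda_{I'}$ contribute $O(T^\ep\rho^2m'^2\beta^*)$ in all, by the bound on $\sum c_h$. Each of the other arcs contributes $O(T^\ep mm'(\lambda_I^{-2}+\lambda_{I'}^{-2}))$. So the weighted count is
\[
\ll T^\ep(\rho^2m'^2\beta^*+mm'\Sigma),
\]
where $\Sigma$ is the sum of $|v_0|^{-2}$ over primitive vectors of length at most $T$ within angle $O(B/m+T^\ep\beta^*)$ of a coordinate axis. Multiplying by $J\beta\min(\beta,1/n)$, we find that this range of $h$ contributes to \eqref{diff}
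\[
\ll T^\ep\Big(\frac Jn+\min\Big(1,\frac m{\rho T^\delta}\Big)\Sigma\Big).
\]
If $m\le\rho$, this is $O(T^{-\delta+\ep})$, because $\Sigma\ll\log T$. If $m>\rho$, then $\beta^*\le1/J$ and $B/m\le B/\rho=K^{3/4}T^{-1/2}\le T^{-1/56}$, so $\Sigma\ll T^{-1/60}+\lambda^{-2}$ by \eqref{sector}. This proves Proposition \ref{vdc}, and with it Theorems \ref{main} and \ref{smooth}. \qed

\end{document}
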